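\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sI}{\mathsf I}
\newcommand{\sF}{\mathsf F}
\newcommand{\sK}{\mathsf K}
\newcommand{\sB}{\mathsf B}
\newcommand{\irr}{^{\rm irr}}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1.} \textit{#2}}
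\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The quantum groups between $S_N$ and $B_N^{\#+}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $N$, we classify the compact matrix quantum groups $S_N\subset G\subset O_N^+$ with reducible fundamental representation. No easiness is assumed. The $(N-1)$-dimensional subrepresentation generates one of seven quantum groups $H$, and for each $H$ we find all possible $G$. They arise from graph products of quantum groups, crossed by a discrete group with at most three generators. This answers a question of Gromada and Weber for large $N$. The main tool is a normal form theorem for tensor products of representations coming from several copies of an almost simple quantum group.
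\end{abstract}

\maketitle

\section*{Introduction}

By Woronowicz's Tannaka--Krein duality \cite{Wor88}, a compact matrix quantum group $S_N\subset G\subset O_N^+$ is described by a category of linear combinations of set partitions. It is \emph{easy} if single partitions suffice \cite{BS09}, and the easy quantum groups have been classified \cite{RW16}. Much less is known in general. The difficulty is that a relation can be arbitrarily long, and that the usual operations for shortening a partition can send a linear combination to zero.

Gromada and Weber \cite{GW20} studied the quantum groups in this interval whose fundamental representation is reducible, that is, those with $S_N\subset G\subset B_N^{\#+}$. The fundamental representation is then a sum $v\oplus r$, where $r$ is one-dimensional, and $v$ generates a quantum group $G\irr\subset O_{N-1}^+$. Given $H$, they constructed three quantum groups $G$ with $G\irr=H$. In \cite[Section 5.5]{GW20} they posed the problem of finding all of them.

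Later work produced many more solutions. The paper \cite{GW22} introduces products interpolating $H\times\hat\Z_2$ and $H*\hat\Z_2$. It also transfers classification results for two-coloured partitions, such as \cite{MW21}, to this setting; see also \cite{Gro22}. These classification results assume that the intertwiners are given by partitions of some kind. The list of possible $H$ is a problem in itself, since it includes the Banica--Bichon conjecture that $S_N$ is maximal in $S_N^+$. That conjecture was proved for $N\le5$ in \cite{BB09,Ban21}, and the recent paper \cite{McC26} excludes relations with at most six points or three summands. The maximality of the orthogonal group in its half-liberation was proved in \cite{BBCC13}.

In this article we determine the whole interval $S_N\subset G\subset B_N^{\#+}$ for large $N$. It contains ten easy quantum groups and a continuum of others. The underlying reason for the answer is that $G$ contains many conjugate copies of the projective version of $H$, and that these copies can interact in very few ways. Two of them may coincide or commute, and one-dimensional representations may satisfy group relations. Every other relation follows from these.

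Several ideas come from elsewhere. Graph products of quantum groups are due to Caspers and Fima \cite{CF17}. Crossed products were used to describe half-liberations by Bichon and Dubois-Violette \cite{BD13}, and were combined with graph products by Mang \cite{Man}. Additive semigroups appear as parameters in \cite{MW21}. Our normal form theorem imitates the theory of descents in Coxeter groups; a related problem for subfactors is treated in \cite{Liu15}. The estimate in Section~\ref{secc.gap} is a variant of \.Zuk's spectral criterion \cite{Zuk03,VV19}. It uses the positivity of multipliers from \cite{PV15} and the lowest weight vectors of \cite{Jon12}.

\section{Main results}

Throughout, $N$ exceeds an absolute constant, which we do not compute. We put $n=N-1$ and $\N=\{1,2,\dots\}$. Let $V\subset\C^N$ be the standard representation of $S_N$. We regard $S_N$, $S_N^+$ and their glued products $S_N'$, $S_N'^+$ with $\hat\Z_2$ as subgroups of $O_n^+$ through their action on $V$. By an \emph{extension} of $H$ we mean a quantum group $S_N\subset G\subset B_N^{\#+}$ with $G\irr=H$. Its Hopf $*$-algebra $\Oo(G)$ is generated by $\Oo(H)$ and a group-like element $r$ with $r^2=1$ that is trivial on $S_N$.

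\subsection{Warm up example}

Take $H=S_N^+$. The three extensions of \cite{GW20} are obtained by putting $r=1$, by making $r$ central, and by imposing no relation. There is a fourth one: require that $v_{ij}$ commutes with $rv_{kl}r$. This gives the algebra $(\Oo(S_N^+)\otimes\Oo(S_N^+))\rtimes\Z_2$, and $S_N$ embeds diagonally. We will see that there is no fifth.

In this example a group permutes some copies of $H$, and a graph records which copies commute. The general construction follows this pattern.

\subsection{Main theorems}

\begin{defn}\label{D.datum}
Let $L$ be one of $S_N$, $S_N^+$, $SO_n$ ($n$ odd), $O_n$ ($n$ even), $O_n^*$, $O_n^+$, with its $n$-dimensional representation $w$. A \emph{datum} for $L$ consists of the following.
\begin{enumerate}
\item A group $\Pi$ with generators $r,s,\epsilon$ of order at most two, admitting a character $\chi$ such that $\chi(r)=1$, and $\chi(s)=-1$ exactly when $L=SO_n$. If $L$ is $S_N$ or $O_n$, we require $\chi(\epsilon)=-1$. Otherwise we require $\epsilon=1$.
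\item A subgroup $\Lambda$ containing $s$ and having $\epsilon$ in its centre.
\item A set $E=E^{-1}=\Lambda E\Lambda\subset\Pi\setminus\Lambda$ with $e\epsilon e^{-1}\in\Lambda$ for all $e\in E$.
\end{enumerate}
Let $\cM$ be the quotient of $\Oo(L)*\C\Pi$ by the relations
$$[w_{ij},\lambda]=0\quad(\lambda\in\Lambda),\qquad [w_{ij},ew_{kl}e^{-1}]=0\quad(e\in E),$$
together with $\det w=\epsilon$ if $L$ is $S_N$ or $O_n$. We denote by $G(L,\Pi,\Lambda,E)$ the quantum group generated in $\cM$ by $v=ws$ and $r$.
\end{defn}

\begin{mainthm}\label{TA}
The extensions of the following quantum groups $H$ are exactly the quantum groups $G(L,\Pi,\Lambda,E)$ with $L$ and $s$ as indicated.
$$\begin{array}{c|cccccc}
H&S_N&S_N'&S_N^+&S_N'^+&O_n,\ n\text{ odd}&O_n,\ n\text{ even}\\\hline
L&S_N&S_N&S_N^+&S_N^+&SO_n&O_n\\
s&=1&\ne1&=1&\ne1&\ne1&\text{arbitrary}
\end{array}$$
In the first five columns, the extension determines the datum.
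\end{mainthm}

We make no uniqueness claim in the last column.

For $H=O_n^*$ or $O_n^+$ we define three families. Let $D_\infty=\langle r,s\rangle$ be the infinite dihedral group and put $t=sr$. For $D\subset\N$, let
$$G_D(H)=G\Big(H,D_\infty,\langle s\rangle,\bigcup_{d\in\N\setminus D}\langle s\rangle t^d\langle s\rangle\Big).$$
For $m\in\N$ and $k\in\N\cup\{\infty\}$, let
$$G_{m,k}(H)=G(H,\Pi,\Lambda,\Pi\setminus\Lambda),\qquad \Pi=D_\infty/\langle t^{2mk}\rangle,\quad\Lambda=\langle s,t^m\rangle .$$
Finally, let $w_l$, $l\in\Z_m$, be the coordinate matrices of the group $U_n^m$. Form $\Oo(U_n^m)\rtimes D_\infty$ with $sw_ls=\bar w_{2-l}$ and $rw_lr=\bar w_{1-l}$. Impose
$$(\det w_1\cdots\det w_m\,t^{mn})^k=1,$$
and let $G'_{m,k}$ be generated by $v=w_1s$ and $r$. In both families, $k=\infty$ means that the relation is omitted.

\begin{mainthm}\label{TB}
Let $H=O_n^*$ or $O_n^+$. The following is a list of all extensions of $H$, without repetitions.
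\begin{enumerate}
\item $H$ itself, with $r=1$.
\item $G_D(H)$, where $D\subset\N$ is closed under addition, possibly empty.
\item $G_{m,k}(H)$, where $m\in\N$ and $k\in\N\cup\{\infty\}$.
\item For $H=O_n^*$ only: $G'_{m,k}$, where $k=\infty$ or $mk$ is even.
\end{enumerate}
\end{mainthm}

The next result shows that no case is missing.

\begin{mainthm}\label{TC}
If $S_N\subset G\subset B_N^{\#+}$, then $G\irr$ is one of
$$S_N,\quad S_N',\quad S_N^+,\quad S_N'^+,\quad O_n,\quad O_n^*,\quad O_n^+.$$
Hence Theorems \ref{TA} and \ref{TB} describe all quantum groups between $S_N$ and $B_N^{\#+}$.
\end{mainthm}

\subsection{Examples}

\begin{ex}
For $H=S_N^+$ we have $\Pi=\langle r\rangle$, and we obtain the four extensions above. For $H=S_N'^+$, take $\Pi=D_\infty$ and $\Lambda=\langle s\rangle$. The sets $E$ then correspond to arbitrary subsets of $\N$. So $S_N'^+$ has a continuum of extensions, while $O_n^*$ and $O_n^+$ have countably many.
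\end{ex}

\begin{ex}
For $H=S_N$, either $r=1$, or $\Pi$ is dihedral and the order $k$ of $\epsilon r$ is even or infinite. Write $c=(\epsilon r)^{k/2}$ if $k<\infty$. The possibilities are $\Lambda=\langle\epsilon\rangle$ with $E=\emptyset$ or $E=\Lambda c$, and $\Lambda=\langle\epsilon,c\rangle$ with $E=\emptyset$ or $E=\Lambda(\epsilon r)^{k/4}$, whenever these expressions make sense.

For $H=S_N'$, every quotient of $\Z_2^2*\Z_2$ in which $s$ and $\chi$ survive occurs as $\Pi$. Thus a group has to appear among the parameters.
\end{ex}

\section{Preliminaries}

\subsection{Quantum groups}

We refer to \cite{NT13} for background. All our Hopf $*$-algebras $\Oo$ belong to compact quantum groups of Kac type and come with a Hopf $*$-homomorphism to $\Oo(S_N)$, called restriction. Representations are unitary and finite-dimensional. We write tensor products by juxtaposition and $d(U)$ for the dimension. A \emph{constituent} is an irreducible subrepresentation. Frobenius reciprocity is used without comment. The quantum group $\langle G,G'\rangle$ is defined by intersecting the intertwiner spaces of $G$ and $G'$.

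We put $\Ad y(b)=y(b\otimes1)y^*$. As a representation, this is $y\bar y$. If $y$ and $y\otimes z$ (or $z\otimes y$) are representations, then so is $z$. Consequently, if $\Ad W$ agrees with $\Ad y$ on one tensor factor, then $W=y\otimes z$ for a unique representation $z$.

\begin{lem}\label{L.theta}
Let $x$ be a representation. An element $c\in\Oo$ commutes with the coefficients of $\bar xx$ if and only if $x(1\otimes c)x^*=1\otimes\theta_x(c)$ for some $\theta_x(c)\in\Oo$. The map $\theta_x$ is an injective $*$-homomorphism. It sends representations to representations with the same restriction to $S_N$. In particular, $\Ad(x\otimes y)$ preserves the second tensor factor if and only if the coefficients of $\bar xx$ and $y\bar y$ commute.
\end{lem}
\begin{proof}
Both conditions on $c$ say that $1\otimes c$ commutes with all $x^*(b\otimes1)x$. The rest follows from $x_{kl}c=\theta_x(c)x_{kl}$ and the remarks above.
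\end{proof}

A \emph{square} is a relation $x_{ij}y_{kl}=y'_{kl}x'_{ij}$ between four representations. By unitarity it can be read starting from any of its four corners. It implies $\theta_x(\Ad y)=\Ad y'$ and $\theta_{y'}(\Ad x')=\Ad x$.

\begin{lem}\label{L.enlarge}
The algebra $\Oo$ embeds in the Hopf $*$-algebra obtained by freely adjoining either of the following.
\begin{enumerate}
\item A representation $y$, with $\bar y$ unitary, such that $\Ad y=\beta$. Here $\beta$ is a given trace-preserving action on $\End(V^{\otimes k})$ extending that of $S_N$, and $y$ restricts to $V^{\otimes k}$.
\item A group-like $\gamma$, trivial on $S_N$, such that $\gamma a\gamma^{-1}=a'$. Here $a,a'\colon\Oo(P)\to\Oo$ are given Hopf $*$-embeddings with the same restriction to $S_N$.
\end{enumerate}
\end{lem}
\begin{proof}
The new relations are intertwiner relations, so we obtain Hopf $*$-algebras. It suffices to solve the relations in a faithful $*$-representation of $\Oo$. Let $M$ be the finite von Neumann algebra of the Haar state. For (1), put $d=n^k$. Two unital embeddings $M_d(\C)\to M_d(M)$ are unitarily conjugate, which gives $y$. Preservation of the trace means $y^t\bar y=1$, so $\bar y$ is unitary by finiteness. For (2), both maps preserve the Haar state, so they give faithful normal representations of $L^\infty(P)$ on $L^2(M)$. These become unitarily equivalent after a sufficiently large infinite amplification.
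\end{proof}

\subsection{The symmetric group}

We have $VV=1\oplus V\oplus V_-\oplus V_+$, where $V_-$ is the exterior square, $d(V_-)=\binom n2$ and $d(V_+)=\binom n2-1$. Let $\bar e_i\in V$ be the projections of the basis vectors. The algebra $\End_{S_N}(VV)$ is spanned by the identity $\sI$, the flip $\sF$, the cup-cap $\sK$ and the four-block $\sB=\sum_i(\bar e_i\otimes\bar e_i)(\bar e_i\otimes\bar e_i)^*$. On $V_-$, $V_+$, $V$, $1$, the operator $a\sI+b\sF+c\sK+d\sB$ has the eigenvalues
\begin{equation}\label{eq.eig}
a-b,\qquad a+b,\qquad a+b+d\tfrac{N-2}N,\qquad a+b+cn+d\tfrac{N-1}N .
\end{equation}
Rotation exchanges $\sI$ and $\sK$, and partial transposition exchanges $\sF$ and $\sK$. Each fixes the other two operators. We write $V_j\subset V^{\otimes j}$ for the range of the Jones--Wenzl projection $f_j$.

\begin{lem}\label{L.SN}
The following hold for representations of $S_N$.
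\begin{enumerate}
\item $V$ and $V_-$ are primitive, that is, not induced from a proper subgroup.
\item An $S_N$-C*-algebra whose underlying representation is $VV$ is isomorphic to $\End V$.
\item If $Y\subset V^{\otimes4}$, $d(Y)\le2n^2$ and $YV\supset V_3$, then $Y\supset V_2$.
\item The only finite subgroup of $PU_n$ containing $S_N$ is $S_N$.
\end{enumerate}
\end{lem}
\begin{proof}
A transitive $S_N$-set with at most $n^2$ points has $1$, $2$, $N$, $2N$ or $\binom N2$ points \cite[Theorem 5.2B]{DM96}. The last three numbers divide neither $n^2$ nor $\binom n2$. Since $V$ and $V_-$ are irreducible under $A_N$, this gives (1). In (2), the sign representation does not occur, so the centre is trivial. The algebra is then that of an irreducible projective representation of dimension $n$, which is $V$ up to scalars.

In (3), all constituents of $Y$ lie in $VV$. The representation $V_3$ contains the Specht modules $(N)$, $(N-3,1,1,1)$ and $(N-3,3)$. By the branching rule, these force $V$, $V_-$ and $V_+$ to occur in $Y$.

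In (4), the conjugates of the transpositions generate a subgroup of $U_n$. It is finite, since it is finite modulo scalars and has determinants $\pm1$. It is a primitive complex reflection group of rank $n>8$, so it equals $S_N$ by \cite{ST54}. The normalizer of $S_N$ in $PU_n$ is $S_N$.
\end{proof}

\subsection{Projective versions}\label{secc.P}

The coefficients of $vv$ generate the projective version $PH$ of $H$. For the seven quantum groups of Theorem~\ref{TC}, it is one of
$$P=S_N,\quad S_N^+,\quad PO_n,\quad PU_n,\quad PO_n^+.$$
See \cite{BV10,BD13} for $PO_n^*=PU_n$. We call an irreducible representation \emph{large} if its dimension exceeds one. We use the following standard facts.

\begin{enumerate}
\item[(P1)] A large representation of $P$ has dimension at least $n$ and generates $\Rep P$. All non-trivial irreducible representations of $O_n^*$ and $O_n^+$ have dimension at least $n$.
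\item[(P2)] If $P=S_N$, or $P=PO_n$ with $n$ even, there is one non-trivial character $\epsilon$, and its kernel $P^\circ$ is simple. Otherwise all non-trivial irreducible representations are large.
\item[(P3)] The only non-trivial automorphism of any $P$ that fixes $S_N$ pointwise is complex conjugation on $PU_n$.
\end{enumerate}

For the groups, (P3) follows from their known automorphism groups. For $S_N^+$, apply Schur's lemma to $V$. For $PO_n^+$, the space $\Mor(V_2V_2,V_2)$ is one-dimensional, so the algebra structure on $1\oplus V_2$ is unique up to isomorphism. An automorphism therefore comes from an $S_N$-equivariant automorphism of $\End V$, which is trivial.

A large representation $A$ is \emph{regular} unless $\epsilon$ exists and $A\epsilon\cong A$. Each $P$ has regular representations of different dimensions.

\subsection{Graph products}

A sequence of vertices of a simple graph is \emph{reduced} if between any two occurrences of a vertex $i$ there is a vertex neither equal nor adjacent to $i$. A vertex is \emph{initial} if it has an occurrence preceded only by vertices adjacent to it. \emph{Final} vertices are defined symmetrically. Putting $i$ in front of a reduced sequence keeps it reduced exactly when $i$ is not initial. Adjacency is written $\sim$.

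A datum makes $\Pi/\Lambda$ into a graph, with $\pi\Lambda\sim\pi'\Lambda$ if $\pi^{-1}\pi'\in E$. A \emph{reduced product} in $\cM$ is an element
$$(\pi_1c_1\pi_1^{-1})\cdots(\pi_kc_k\pi_k^{-1})\,\pi,\qquad k\ge1,$$
where the $c_j$ are coefficients of large representations of $L$ and the sequence $(\pi_j\Lambda)$ is reduced. The next lemma does not use that $r,s,\epsilon$ generate $\Pi$.

\begin{lem}\label{L.model}
The algebras $\Oo(L)$ and $\C\Pi$ embed in $\cM$. The algebra $\cM$ is spanned by $\Pi$ and the reduced products, and its Haar state vanishes on $\Pi\setminus\{1\}$ and on the reduced products. The quantum group $G(L,\Pi,\Lambda,E)$ is an extension of the quantum group $H$ indicated in Theorem~\ref{TA}, or of $L$ if $L=O_n^*,O_n^+$.
\end{lem}
\begin{proof}
As an algebra, $\Oo(L)=\Oo^\circ\otimes\C\langle\epsilon\rangle$. If $\epsilon\ne1$, we take for $\Oo^\circ$ the functions invariant under right translation by a transposition. Comparing presentations, $\cM$ is the crossed product by $\Pi$ of the graph product of copies of $\Oo^\circ$ over $\Pi/\Lambda$. The graph product is the direct sum of $\C1$ and the span of the reduced words in elements of Haar integral zero \cite{CF17}.

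The coefficients of large representations span $(\Oo^\circ\ominus\C1)\otimes\C\langle\epsilon\rangle$. The element $\pi_j\epsilon\pi_j^{-1}$ fixes the vertex $\pi_j\Lambda$ and all its neighbours, so moving it to the right end of a reduced product keeps the sequence reduced. Hence the reduced products span a complement of $\C\Pi$. This complement is a subcoalgebra, so the Haar state vanishes on it.

To restrict to $S_N$, send $\pi$ to the trivial or the sign character according to $\chi(\pi)$, and send $ws$ to $V$. Finally, $ws$ generates $L$ if $s=1$, and the glued product of $L$ with $\hat\Z_2$ otherwise.
\end{proof}

\section{Walls and reduced words}\label{sec.walls}

Fix one of the five quantum groups $P$. A \emph{wall} in $\Oo$ is a Hopf $*$-embedding $a\colon\Oo(P)\to\Oo$ compatible with restriction to $S_N$. It defines a full subcategory $\cA\cong\Rep P$ of the representations, which we also call a wall. For $P=PO_n,PU_n,PO_n^+$ we identify $a$ with the resulting action on $\End V$. Two walls \emph{coincide} or \emph{commute} if their images do. By (P1), walls that share a large object coincide.

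\subsection{Descents}

We write $\cA U$ for the set of constituents of all $AU$ with $A\in\cA$, and similarly $U\cB$ and $\cA\cB$. A wall $\cA$ is a \emph{left descent} of an irreducible $U$ if $U\bar U$ contains a large object of $\cA$. Right descents are defined using $\bar UU$. All statements below have mirror versions.

\begin{lem}\label{L.dim}
Suppose that $\cA$ is not a left descent of $U$.
\begin{enumerate}
\item If $A\in\cA$ is regular, then $AU$ is irreducible.
\item Let $X$ be irreducible with $d(X)>2$, $\bar XX\in\cA$ and $X\bar X$ in a wall $\cC$. Then every constituent $Z$ of $XU$ satisfies $d(Z)>d(U)$ and has $\cC$ as a left descent.
\item If $U'\in\cA U$ and $\cA$ is not a left descent of $U'$, then $d(U')=d(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
Only $1$ and $\epsilon$ can contribute to $\End(XU)=\Mor(\bar XX,U\bar U)$, each at most once. This proves (1). If $\epsilon$ contributes, it gives a unitary of trace zero, so the two constituents of $XU$ have equal dimension. Thus $d(Z)\ge d(X)d(U)/2>d(U)$. If $\cC$ were not a left descent of $Z$, the same inequality applied to $U\subset\bar XZ$ would give $d(U)>d(Z)$. This proves (2), and (3) follows by symmetry.
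\end{proof}

\begin{lem}\label{L.transport}
Suppose that $\cA$ is not a left descent and $\cB$ is not a right descent of $U$. If $\Mor(AU,UB)\ne0$ for a large $A\in\cA$ and some $B\in\cB$, then $\cA U=U\cB$.
\end{lem}
\begin{proof}
We first remove the effect of the sign characters. For this we work in the $2$-category of bimodules over Q-systems, see \cite{BKLR15}. If $P$ has no sign character, the factors $\iota,\kappa$ below are trivial.

The largest subobject $Q$ of $U\bar U$ lying in $\cA$ is a subalgebra, equal to $1$ or $1\oplus\epsilon$. So $U=\iota U_1$ with $\iota\bar\iota=Q$. Let $\cA_1$ be the category of $Q$-bimodules in $\cA$. For $A'\in\cA$,
$$\Mor(\bar\iota A'\iota,U_1\bar U_1)\cong\Mor(A',U\bar U)=\Mor(A',Q)\cong\Mor(\bar\iota A'\iota,1).$$
Hence $U_1\bar U_1$ has no non-trivial constituent in $\cA_1$. Doing the same on the right, we get $U=\iota U_2\bar\kappa$ and a category $\cB_1$. Now $A_1U_2$ and $U_2B_1$ are irreducible for all irreducible $A_1\in\cA_1$ and $B_1\in\cB_1$.

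The hypothesis gives $A_1U_2\cong U_2B_1$ for a constituent $A_1$ of $\bar\iota A\iota$. Here $d(B_1)=d(A_1)\ge d(A)/2>1$. By reciprocity and irreducibility, also $\bar A_1U_2\cong U_2\bar B_1$. So the constituents of $A_1'U_2$ lie in $U_2\cB_1$ for every $A_1'$ in the tensor category generated by $A_1$.

If $Q=1$, this category is $\cA$. Otherwise $\cA_1$ is $\Z_2$-graded with trivial component $\Rep P^\circ$, and $A_1\bar A_1$ generates this component by (P2). In both cases, each $A'\in\cA$ satisfies $A'\iota\cong\iota A_1'$ for such an $A_1'$, namely $A'$ itself or its restriction to $P^\circ$. Since $B_1'\bar\kappa\subset\bar\kappa(\kappa B_1'\bar\kappa)$ for $B_1'\in\cB_1$, we obtain $\cA U\subset U\cB$. The other inclusion is symmetric.
\end{proof}

\subsection{Two walls}

\begin{prop}\label{P.comm}
Let $a,b$ be walls that do not coincide and satisfy $\cA\cB=\cB\cA$. If $P=PU_n$ or $PO_n^+$, assume also the following.
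\begin{itemize}
\item $a=\Ad\bar x$ and $b=\Ad y$ for representations $x,y$ restricting to $V$.
\item An automorphism of the Hopf $*$-algebra generated by $a$ and $b$ exchanges $a$ and $b$.
\end{itemize}
Then $a$ and $b$ commute.
\end{prop}
\begin{proof}
Let $A\in\cA$ and $B\in\cB$ be regular. Then $AB$ is irreducible and lies in $B'A'$ for irreducible $B'\in\cB$, $A'\in\cA$. The object $A'$ is large, since otherwise $A\bar A\subset B'\bar B'$. By Lemma~\ref{L.dim}(2), $\cA$ is a right descent of $AB$. So $\Mor(BA'',\bar AAB)\ne0$ for a large $A''\in\cA$, and Lemma~\ref{L.transport} gives $\cA B=B\cA$.

As $B$ is regular, the functors $A\mapsto AB$ and $A\mapsto BA$ are fully faithful on $\cA$. We obtain a unitary tensor autoequivalence $\Phi$ of $\cA$ and unitaries $\sigma_A\colon AB\to B\Phi(A)$, natural and multiplicative in $A$.

\step1{The cases $P=S_N,S_N^+$.}
Take $B=V$ and the algebra $Q=\C^N$ in $\cA$. We have $\Phi(V)\cong V$, because $V\Phi(V)\cong VV$ under $S_N$. The algebra $\Phi(Q)$ is commutative, since $V_-$ does not occur in it. So it is $\C^N$ as an $S_N$-algebra. Thus $\sigma_Q$ is a magic unitary $(p_{ij})$ with entries in $\End V$ and $gp_{ij}g^{-1}=p_{g(i)g(j)}$ for $g\in S_N$.

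The off-diagonal entries have a common rank, which is $0$ or $1$. In the second case, the range of $p_{ij}$ is spanned by $\alpha\bar e_i+\beta\bar e_j$. Orthogonality in rows and columns gives $|\alpha|^2=|\beta|^2=|\alpha+\beta|^2/N$, which is impossible for $N>4$. So $\sigma_Q$ is the flip. The representations $Q$ and $\Phi(Q)$ on $\C^N$ are equivalent through an $S_N$-intertwiner, hence equal. Therefore the walls commute.

\step2{The case $P=PO_n$.}
For a compact group $P$, a natural multiplicative family of unitaries on $A\otimes\C^d$ has the form $\sum_gA(g)\otimes p_g$, with finitely many orthogonal projections $p_g$. For a braiding of $\Rep P$, composed with the flip, the elements $g$ that occur form a conjugation invariant set. The groups $PO_n$ and $PU_n$ have no non-trivial finite conjugacy class, so the flip is their only unitary braiding. Hence $\Phi$ is symmetric. By Tannaka duality, it comes from an automorphism of $P$.

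Take $B=V_-$. The family $\sigma$ now gives projections $p_g$ on $V_-$ that are permuted by $S_N$. By primitivity there is only one. So $a(f)B_{kl}=B_{kl}a(\alpha f)$ for an automorphism $\alpha$ of $\Oo(P)$. Since $B\subset BB$, we have $\alpha=\alpha^2$, so $\alpha$ is the identity.

\step3{The cases $P=PU_n,PO_n^+$.}
Take $B=V_2$ and $Q=\bar xx$. Then $\Phi(Q)\cong Q$ as algebras. For $PO_n^+$ this is the uniqueness noted in Section~\ref{secc.P}. For $PU_n$, the inclusion $B\subset BB$ gives $B\Phi(A)\subset BB\Phi^2(A)$, so $\Phi(A)\cong\Phi^2(A)$ for irreducible $A$. The automorphism inducing $\Phi$ thus fixes all irreducible representations, and so it is inner.

It follows that $QB\cong BQ$ is a $Q$-bimodule. Every $Q$-bimodule has the form $\bar xB'x$, and comparing left modules gives $xB\cong B'x$. Since $\dim\End(xB\bar x)=\dim\Mor(QB,BQ)=2$, the representation $W=xy$ satisfies
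$$W\bar W=1\oplus A'\oplus B'\oplus B'',\qquad x\bar x=1\oplus A',$$
with irreducible summands and $d(B'')=(n^2-1)^2$.

The constituents of $B'x$ and $B'B'x$ have the form $xC$ with $C\in\cB$. Among these, only $x$ can occur in $A'x$, where it has multiplicity one. So $A'$ is contained neither in $B'$ nor in $B'B'$. In particular $B'$ is self-conjugate, and then $B''\not\subset B'B'$ by dimension. Hence $Q'=1\oplus B'$ is an $\Ad W$-invariant $*$-subalgebra of $\End(V\otimes V)$. The only other one of dimension $n^2$ is $\End V\otimes1$.

By Lemma~\ref{L.SN}(3) and (2), $Q'\cong\End V$ under $S_N$. Its multiplicity space $V'$ satisfies $V'V\cong VV$, so $V'\cong V$. Thus $Q'=R(1\otimes\End V)R^*$ for a unitary $R\in\End_{S_N}(VV)$. Since $A'\perp B'$, the partial transpose of $R$ is unitary too.

Conjugation by $W^*$ preserves the commutant of $Q'$. Take complex conjugates and reverse the legs. As $\bar R=R^*$ and $\sF R\sF=R$, we find that $\Ad(\bar y\otimes\bar x)$ preserves $R^*(1\otimes\End V)R$. Now the intertwiners of $W\bar W$ are rotations of the fixed vectors of $\bar xx\,y\bar y\,\bar xx\,y\bar y$. By the symmetry assumption, $\Ad(\bar y\otimes\bar x)$ and $\Ad W$ therefore have the same invariant subalgebras. So $R^*(1\otimes\End V)R=Q'$. Then $R^2$ normalizes both tensor factors and commutes with $S_N$, so it is scalar.

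We may thus assume that $R=\alpha\sI+\beta\sF+\gamma\sK+\delta\sB$ has real coefficients. Both $R$ and its partial transpose have eigenvalues $\pm1$, so $|\alpha\pm\beta|=|\alpha\pm\gamma|=1$. If $\alpha=0$, then $|\gamma|=1$ and $|\delta|\le3$, and the last eigenvalue in \eqref{eq.eig} is too large. Otherwise $\beta=\gamma=0$, and the last two eigenvalues force $\delta=0$. Hence $Q'=1\otimes\End V$, and Lemma~\ref{L.theta} finishes the proof.
\end{proof}

\subsection{The normal form theorem}

\begin{defn}\label{D.system}
A \emph{system of walls} consists of the following.
\begin{itemize}
\item A simple graph, whose vertices are called \emph{labels}, and a set of \emph{sites}.
\item For each site $p$, a set of labels $\cI_p$ and walls $a_{p,i}$ for $i\in\cI_p$.
\item A collection of \emph{letters} $X\colon p\to q$, each with a label $i\in\cI_p\cap\cI_q$. A letter is an irreducible representation with $d(X)>2$, $X\bar X\in\cA_{p,i}$ and $\bar XX\in\cA_{q,i}$.
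\end{itemize}
Conjugates of letters are letters, and large objects of $\cA_{p,i}$ are letters $p\to p$ with label $i$. We require two axioms.
\begin{enumerate}
\item[(S1)] For $i\ne j$ in $\cI_p$, the walls $\cA_{p,i}$ and $\cA_{p,j}$ do not coincide. If $\cA_{p,i}\cA_{p,j}=\cA_{p,j}\cA_{p,i}$, then $i\sim j$.
\item[(S2)] If $X\colon p\to q$ has label $i$ and $j\in\cI_p$ is adjacent to $i$, then $j\in\cI_q$ and $a_{p,j}(f)X_{kl}=X_{kl}a_{q,j}(f)$ for all $f\in\Oo(P)$.
\end{enumerate}
A \emph{reduced word} is a product of composable letters whose sequence of labels is reduced.
\end{defn}

By (S2), adjacent walls at one site commute.

\begin{thm}\label{T.normal}
A non-empty reduced word has no one-dimensional constituent.
\end{thm}
\begin{proof}
Let $\omega=X_1\cdots X_k\colon p\to q$ be a reduced word with labels $i_1,\dots,i_k$, and let $U$ be a constituent. We prove two statements by induction on $k$.
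\begin{enumerate}
\item[$(\mathrm D_k)$] If $\cA_{p,i}$ is a left descent of $U$, then $i$ is initial.
\item[$(\mathrm T_k)$] If $i$ is not initial, $j$ is not final and $\cA_{p,i}U=U\cA_{q,j}$, then $i=j$, and $i$ is adjacent to all of $i_1,\dots,i_k$.
\end{enumerate}
The theorem follows from $(\mathrm D_k)$ and Lemma~\ref{L.dim}(2). The case $k=0$ is clear from (S1). For $k\ge1$, write $\omega=\omega_0X_k=X_1\omega'$. Choose constituents $U_0$ of $\omega_0$ and $U'$ of $\omega'$ with $U\subset U_0X_k$ and $U\subset X_1U'$.

We use the following consequence of Lemma~\ref{L.transport}. Let $X$ be a letter with $X\bar X\in\cB$. Suppose that $\cA$ is not a left descent and $\cB$ is not a right descent of $Z$. Then
\begin{equation}\label{eq.new}
\cA\text{ is a left descent of a constituent of }ZX\quad\Longrightarrow\quad\cA Z=Z\cB .
\end{equation}
Indeed, $\Mor(AZX,ZX)=\Mor(AZ,ZX\bar X)$.

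\step1{Proof of $(\mathrm D_k)$.}
Suppose that $i$ is not initial. Since $i_k$ is not final in $\omega_0$, the statement $(\mathrm D_{k-1})$ and its mirror version allow us to apply \eqref{eq.new} to $U_0X_k$. By $(\mathrm T_{k-1})$, $i=i_k$ is adjacent to all earlier labels. So $i$ is initial after all.

\step2{Under the hypotheses of $(\mathrm T_k)$, we have $i\sim i_1$.}
Put $\cA=\cA_{p,i}$, $\cC=\cA_{p,i_1}$ and $\cB=\cA_{q,j}$. If $k=1$, then $\cA X_1\bar X_1=X_1\cB\bar X_1=X_1\bar X_1\cA$. Taking powers gives $\cA\cC=\cC\cA$, and (S1) applies.

Let $k\ge2$, and call $(\omega,U,i,j)$ \emph{bad} if it satisfies the hypotheses of $(\mathrm T_k)$ and $i\not\sim i_1$. Take a bad quadruple and any regular $A\in\cA$. By $(\mathrm D_k)$, the product $AU$ is irreducible. It lies in $UB\subset X_1\omega'B$ for a large $B\in\cB$. As $\omega B$ is reduced, $i_1$ is not initial in $\omega'B$. By $(\mathrm D_k)$ and Lemma~\ref{L.dim}(2), $\cC$ is a left descent of $AU$.

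On the other hand, $AU\subset(AU_0)X_k$. The word $A\omega_0$ is reduced of length $k$, and in it $i_1$ is not initial and $i_k$ is not final. So \eqref{eq.new} shows that $(A\omega_0,AU_0,i_1,i_k)$ is bad.

This operation deletes the last letter and puts an arbitrary regular object in front, taken alternately from $\cA$ and $\cC$. Iterate it more than $k$ times. Write $\cA_l=\cA$ for even $l$ and $\cA_l=\cC$ for odd $l$. For all regular $Y_l\in\cA_l$ we get
$$\cA_0\,Y_1\cdots Y_k=Y_1\cdots Y_k\,\cA_{k+1},\qquad
\cA_1\,Y_0\cdots Y_{k-1}=Y_0\cdots Y_{k-1}\,\cA_k .$$
The product $Z=Y_0\cdots Y_k$ is irreducible by Lemma~\ref{L.dim}(1). The first equation gives $Z=Y_1Z_1$, where $Z_1$ is a constituent of $Y_2\cdots Y_kB$ for a large $B\in\cA_{k+1}$. The second then gives $Z_1\in\cA_1Y_0\cdots Y_{k-1}$. By $(\mathrm D_k)$ and Lemma~\ref{L.dim}(3), $d(Z_1)=d(Y_0\cdots Y_{k-1})$. This means $d(Y_1)=d(Y_k)$. But $k\ge2$, so these two objects can be chosen of different dimensions. Hence there is no bad quadruple.

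\step3{Proof of $(\mathrm T_k)$.}
Let $X_1\colon p\to p'$. Take a regular $A\in\cA$ and a large $B\in\cB$ with $AU\subset UB$. By Step~2 and (S2), $AX_1\cong X_1A'$ for a regular $A'\in\cA_{p',i}$. So $\Mor(X_1A'U',X_1U'B)\ne0$. Hence $\Mor(CA'U',U'B)\ne0$ for an irreducible $C\in\cA_{p',i_1}$.

By $(\mathrm D_k)$, the wall $\cA_{p',i_1}$ is not a left descent of $A'U'$, nor of any constituent of $U'B$. By Lemma~\ref{L.dim}(2), $C$ is one-dimensional. Thus $CA'U'\subset U'B$. Since $C^2=1$ and $C$ commutes with $A'$, we get $A'A'U'\subset U'BB$. Lemma~\ref{L.transport} gives $\cA_{p',i}U'=U'\cB$, and we conclude by $(\mathrm T_{k-1})$.
\end{proof}

\section{Classification of the extensions}

Let $G$ be an extension of $H$. In each case we find a system of walls and apply Theorem~\ref{T.normal}.

\subsection{The split cases}

\begin{proof}[Proof of Theorem~\ref{TA}, first five columns]
Here $L=P$ and $v=ws$ inside $\Oo(H)$, where $w$ generates a wall $a$ and $s$ is a group-like element commuting with $w$. Let $\Pi\subset\Oo(G)$ be the group generated by $r$, $s$ and, if $P=S_N$, the sign character $\epsilon$. Restriction to $S_N$ gives $\chi$.

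Let $\Lambda$ be the centralizer of $a$ in $\Pi$. By (P3) it is also the normalizer. Let $E$ consist of the $e\notin\Lambda$ for which $eae^{-1}$ commutes with $a$. This is a datum, and there is a surjection $\cM\to\Oo(G)$.

Take $\Pi$ as the set of sites and $\Pi/\Lambda$ as the graph of labels. Put $a_{p,p\gamma\Lambda}=\gamma a\gamma^{-1}$. The letters are $\gamma X\gamma'\colon p\to p\gamma\gamma'$ with label $p\gamma\Lambda$, where $X\in\cA$ is large. Axiom (S1) is Proposition~\ref{P.comm}, and (S2) is clear. By Theorem~\ref{T.normal} and Lemma~\ref{L.model}, the surjection preserves the Haar state. So it is an isomorphism.

Conversely, each datum gives an extension by Lemma~\ref{L.model}. Its algebra is all of $\cM$, because $s$ is a constituent of $v^{\otimes3}$ or equals $\det v$. In a graph product, distinct vertex algebras are different, and they commute only if the vertices are adjacent. So the construction above recovers the datum.
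\end{proof}

\subsection{The even orthogonal group}

\begin{proof}[Proof of Theorem~\ref{TA}, last column]
Let $a=\Ad v$. This wall contains $\epsilon=\det v$. By repeated use of Lemma~\ref{L.enlarge}(2), we enlarge $\Oo(G)$ to an algebra in which every wall is $\gamma a\gamma^{-1}$ for a group-like $\gamma$. Let $\Gamma$ be its group of group-like elements.

\step1{The datum.}
Call a word in $v$ and elements of $\Gamma$ \emph{null} if it fixes the vector $T_p$ of some pairing $p$ of its letters $v$. This property is unchanged by inserting or deleting $vv$. So it depends only on the image of the word in $\langle s\rangle*\Gamma=\Z_2*\Gamma$, where $v\mapsto s$. By concatenation, reflection and rotation of pairings, the null words form a normal subgroup. Let $\Pi$ be the quotient. Then $\Gamma\subset\Pi$, and two words with the same image in $\Pi$ have a common constituent. Restriction to $S_N$ defines $\chi$ on $\Gamma$, and it extends to $\Pi$ by $\chi(s)=1$.

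Let $\Lambda$ consist of the images of the words whose coefficients commute with $a$. It is a subgroup containing $s$, and $\epsilon$ is central in it. An element of $\Lambda\cap\Gamma$ is a constituent of such a word. So $\Lambda\cap\Gamma$ is the centralizer of $a$, which is also its normalizer.

Let $E_0$ be the set of $e\in\Gamma\setminus\Lambda$ for which $eae^{-1}$ commutes with $a$, and put $E=\Lambda E_0\Lambda$. We claim that $E\cap\Gamma=E_0$. Suppose that $\gamma=\omega_1e\omega_2$ in $\Pi$, where the words $\omega_1,\omega_2$ commute with $a$. Then $\bar\omega_1\gamma$ and $e\omega_2$ have a common constituent $U$. Conjugation by $U^*$ carries the commuting pair $(a,eae^{-1})$ to $(\gamma^{-1}a\gamma,a)$, which proves the claim.

So $(\Pi,\Lambda,E)$ satisfies all conditions of Definition~\ref{D.datum}, except that $\Pi$ may have more generators.

\step2{The relations.}
For $\lambda\in\Lambda\cap\Gamma$, Lemma~\ref{L.theta} gives
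\begin{equation}\label{eq.R1}
v_{ij}\lambda=\lambda'v_{ij},\qquad\lambda'\in\Lambda\cap\Gamma .
\end{equation}
For $e\in E_0$, the wall $\theta_v(eae^{-1})$ equals $\Ad(\gamma_1v)$ for some $\gamma_1$. So there is a square with sides $v$, $ev$, $\gamma_1v$ and some $x'$. Then $\Ad x'$ is a wall too, so $x'=\gamma_2v\gamma_3$. Thus
\begin{equation}\label{eq.R2}
v_{ij}\,e\,v_{kl}=\gamma_1v_{kl}\gamma_2v_{ij}\gamma_3 ,
\end{equation}
and the words $\gamma_1^{-1}ve$ and $\gamma_1v\gamma_2$ commute with $a$. In $\Pi$ this means
\begin{equation}\label{eq.R3}
s\lambda=\lambda's,\quad ses=\gamma_1s\gamma_2s\gamma_3,\quad\gamma_1\Lambda=se\Lambda,\quad\gamma_1s\gamma_2\Lambda=\Lambda .
\end{equation}
Hence \eqref{eq.R1} and \eqref{eq.R2} also hold in $\cM$ with $v=ws$. So do the relations of $O_n$ and $\det v=\epsilon$.

\step3{The Haar states.}
In a word $\gamma_0v\gamma_1\cdots v\gamma_k$, give the $j$-th letter $v$ the label $\gamma_0s\gamma_1\cdots s\gamma_{j-1}\Lambda$. Relation \eqref{eq.R2} exchanges neighbours with adjacent labels, and \eqref{eq.R1} brings together neighbours with equal labels. So we can collect the letters $v$ into blocks $v^{\otimes l}$ with a reduced sequence of labels. Decompose the blocks into irreducible representations. A one-dimensional summand leads to a shorter word. By induction, every coefficient of the word is a combination of elements of $\Gamma$ and of coefficients of products $\gamma_0X_1\gamma_1\cdots X_l\gamma_l$ with large $X_j$ and reduced labels. The same computation is valid in $\cM$.

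These products are reduced words in the following system. The sites are the elements of $\Pi$, and $\cI_p=p\Gamma\Lambda/\Lambda$, with $a_{p,p\gamma\Lambda}=\gamma a\gamma^{-1}$. The letters are $\gamma X\gamma'\colon p\to p\gamma s^{|X|}\gamma'$, where $X$ is a large representation of $O_n$ of parity $|X|$. Axiom (S1) follows from Step~1 and Proposition~\ref{P.comm}. Axiom (S2) follows from Step~1, the definition of $\gamma_1$ and \eqref{eq.R3}.

By Theorem~\ref{T.normal} and Lemma~\ref{L.model}, the two Haar states agree on all words in $v$ and $r$. So $G=G(O_n,\Pi,\Lambda,E)$. By Lemma~\ref{L.model} again, nothing changes if we intersect $\Pi,\Lambda,E$ with $\langle r,s,\epsilon\rangle$.
\end{proof}

\subsection{The semigroup of an extension}

For the rest of this section, $H=O_n^*$ or $O_n^+$. Put $x=vr$, so that $\bar x=rxr$. Every word in $v,r$ is a word in $x,\bar x$, possibly followed by $r$.

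Let $I_l=\{i\in\Z\mid i\le l\}$, and let $I\subset\Z$ differ from $I_0$ by a finite set. Choose a finite interval $J$ such that $I$ contains everything to the left of $J$ and nothing to its right. Call $I$ \emph{admissible} if $\Ad x^{\otimes J}$ preserves the algebra of operators on the legs $I\cap J$. This does not depend on $J$.

The admissible sets include all $I_l$ and are closed under unions, intersections and translations. Write $i\prec j$ if $i\ne j$ and every admissible set containing $j$ contains $i$. This relation is transitive and translation invariant, and it implies $i<j$. So it is given by $j-i\in D$ for a set $D=D(G)\subset\N$ closed under addition. By taking finite intersections and unions, the admissible sets are exactly those that are downward closed for $\prec$.

The admissible sets will be our sites. The labels are the integers, with $i\sim j$ if they are distinct and incomparable. Let $\cI_I$ consist of those $i$ that can be added to or removed from $I$ without losing admissibility.

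By Lemma~\ref{L.enlarge}(1), we adjoin representations $y_I$ implementing the actions on the legs $I\cap J$. We do this once for each translation class and the smallest $J$. When $J$ grows to the left, we tensor with $x$. For the sets $I_l$ we use the tensor powers of $x$. Define the \emph{edges} $x_{I,i}$ by
$$y_{I\cup\{i\}}=y_I\otimes x_{I,i},\qquad x_{I\cup\{i\},i}=\bar x_{I,i}\qquad(i\in\cI_I\setminus I),$$
where legs are matched by their labels. Put $a_{I,i}=\Ad x_{I,i}$. The edge from $I_{l-1}$ to $I_l$ is $x$. If $i\sim j$ lie in $\cI_I$, the two orders of changing $I$ at $i$ and $j$ give a square.

\begin{lem}\label{L.edges}
Each $a_{I,i}$ is a wall. For distinct $i,j\in\cI_I$, the walls $a_{I,i}$ and $a_{I,j}$ commute if and only if $i\sim j$. If $i\not\sim j$, they are exchanged by an automorphism of the Hopf $*$-algebra they generate.
\end{lem}
\begin{proof}
Start with an edge labelled $i$. Remove the elements greater than $i$ in decreasing order, and then add the missing elements less than $i$ in increasing order. This joins the edge by squares to the edge between $I_{i-1}$ and $I_i$. By Lemma~\ref{L.theta}, $a_{I,i}$ is a wall. Squares also show that adjacent walls commute.

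Let $i\prec j$. Then $i\in I$ and $j\notin I$. If the walls commuted, Lemma~\ref{L.theta} would make $(I\setminus\{i\})\cup\{j\}$ admissible, which it is not.

Let $I'$ be another site with $i,j\in\cI_{I'}$. All elements of the symmetric difference of $I$ and $I'$ are adjacent to both $i$ and $j$. Passing from $I$ to $I'$ through $I\cup I'$, the maps $\theta$ therefore carry the pair $(a_{I,i},a_{I,j})$ isomorphically to $(a_{I',i},a_{I',j})$.

Take $J=\{1-k,\dots,k\}$ and write $x^{\otimes J}=y_I\otimes z_I$. Conjugating and using $\bar x=rxr$, we get $x^{\otimes J}=r\bar z_I\otimes\bar y_Ir$, with the legs relabelled by $l\mapsto1-l$. So $I^*=\{1-l\mid l\notin I\}$ is admissible, and $y_{I^*}=r\bar z_I\gamma_I$ for a group-like $\gamma_I$. It follows that
\begin{equation}\label{eq.refl}
a_{I^*,1-l}=\gamma_I^{-1}a_{I,l}\gamma_I,\qquad l\in\cI_I .
\end{equation}
For $I'=I^*+(i+j-1)$, the pair $(a_{I',i},a_{I',j})$ is thus conjugate to $(a_{I,j},a_{I,i})$. Together with the previous paragraph, this gives the automorphism.
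\end{proof}

Call $G$ \emph{periodic} if two walls $a_{I,i}$ and $a_{I,j}$ with $i<j$ coincide. The least such $j-i$ is the \emph{period}. Theorem~\ref{TB} is the combination of the next two propositions.

\begin{prop}
The map $G\mapsto D(G)$ is a bijection from the non-periodic extensions to the subsets of $\N$ closed under addition. Its inverse is $D\mapsto G_D(H)$.
\end{prop}
\begin{proof}
In $G_D(H)$, put $w_l=t^{l-1}wt^{1-l}$. Then $x^{\otimes k}=(w_1\otimes\cdots\otimes w_k)t^k$. If $I$ is downward closed with respect to $D$, its factors can be moved to the front, so $I$ is admissible. Conversely, let $I$ be admissible, $i\notin I$, $j\in I$ and $i<j$. Apply the counit to all $w_l$ with $l\ne i,j$. By Lemma~\ref{L.theta}, $\Ad w_i$ commutes with $\Ad w_j$, so $j-i\notin D$. Hence $D(G_D(H))=D$. We see in the next proof that period $m$ forces $a_{I_0,m}$ and $a_{I_0,0}$ to coincide. Here they are $\Ad w_m$ and $\Ad w_0$, so $G_D(H)$ is not periodic.

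Now let $G$ be non-periodic. An alternating product $x_{I,i}\bar x_{I,i}x_{I,i}\cdots$ has the same endomorphisms as the corresponding tensor power of $v$. By (P1), its constituents are trivial or have dimension at least $n$. Take the latter as letters. Axiom (S1) follows from Lemma~\ref{L.edges} and Proposition~\ref{P.comm}, and (S2) follows from the squares.

A word in $x,\bar x$ is a path of edges. Using squares, collect its edges into alternating blocks with a reduced sequence of labels, and decompose the blocks. By induction on the length, every non-trivial constituent lies in a non-empty reduced word.

Let $G'$ be non-periodic with $D(G')=D(G)$, and put $\hat G=\langle G,G'\rangle$. This extension has the same admissible sets, and its enlarged algebra maps onto that of $G$. So it is non-periodic, and its reduced words map to reduced words. By Theorem~\ref{T.normal}, and since $r\ne1$ in $G$, no non-trivial irreducible representation of $\hat G$ has a $G$-fixed vector. Hence $G=\hat G$, and likewise $G'=\hat G$.
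\end{proof}

\begin{prop}
The periodic extensions are those in items (1), (3) and (4) of Theorem~\ref{TB}, and these are pairwise different.
\end{prop}
\begin{proof}
Let the walls $i$ and $j=i+m$ coincide at $I$, where $m$ is the period.

\step1{Moving the coincidence to $I_0$.}
If $l\in\cI_I\setminus\{i,j\}$ is adjacent to one of $i,j$, then it is adjacent to both by Lemma~\ref{L.edges}. Changing $I$ at $l$ then preserves the coincidence, by Lemma~\ref{L.theta}. If $i\sim j$, changing $I$ to $I'$ at $i$ also preserves it, because $\cA_{I',j}\subset\bar x_{I,i}\cA_{I,i}x_{I,i}\subset\cA_{I',i}$. The same holds for $j$. So we may assume $i\in I$ and $j\notin I$.

Remove the elements greater than $i$ in decreasing order; each is adjacent to $i$. Then add the missing elements less than $j$ in increasing order; each is adjacent to $j$. We pass through $I_i,\dots,I_{j-1}$. Write $a_l=a_{I_0,l}$. After translating, we see that $a_1,\dots,a_m$ commute, and that $a_l$ coincides with $a_{l-m}$ for $1\le l\le m$.

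The walls $a_1,\dots,a_m$ lie in $\Oo(G)$ and are distinct. By Theorem~\ref{T.normal} for a complete graph, they generate a category $\cN\cong\Rep P^m$. It satisfies $\cN x=x\cN$ by translation invariance, and $\cN r=r\cN$ by \eqref{eq.refl}, since $\gamma_{I_0}=r$. As $vv\in\cN$, every word in $v,r$ with trivial image in $D_\infty$ lies in $\cN$. In particular $U\bar U\in\cN$ for every word $U$.

\step2{Comparison with the model.}
By (P3), either $a_m=a_0$, or $H=O_n^*$ and $a_m$ is $a_0$ composed with complex conjugation. Let $M$ be $G_{m,\infty}(H)$ in the first case and $G'_{m,\infty}$ in the second. The latter is an extension of $O_n^*$ by \cite{BD13}. In $M$ we have $x^{\otimes m}=(w_1\otimes\cdots\otimes w_m)t^m$, and $\bar x$ is $w_0t^{-1}$ or $\bar w_0t^{-1}$, respectively. So $I_0\cup\{m\}$ is admissible for $M$, with the same relation between $a_m$ and $a_0$.

These are intertwiner conditions, so they hold in $\hat G=\langle G,M\rangle$. This extension has period $m$ as well, since a smaller period would pass to $G$. The model $M$ is graded by $D_\infty$, so only words of trivial degree have fixed vectors. For $\hat G$ such words lie in $\cN\cong\Rep P^m$, which is a full subcategory of $\Rep M$. Hence $\hat G=M$, that is, $G\subset M$.

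\step3{The remaining relations.}
Since $U\bar U\in\cN$, the irreducible representations of $M$ stay irreducible on $G$. So $G$ is determined by the group $Z$ of one-dimensional representations of $M$ that are trivial on $G$. As $\cN$ has no non-trivial one-dimensional object, the degree embeds $Z$ in $D_\infty$. The image is normal, because $v\gamma v$ and $r\gamma r$ contain elements of $Z$ whenever $\gamma\in Z$.

If the image contains a reflection, it contains $s$ or $r$. The constituents of degree $s$ lie in $\cN v$ and are large. So $r\in Z$, which is item (1).

Otherwise the image is generated by some $t^K$. The corresponding element of $Z$ shifts the walls $a_1,\dots,a_m$ cyclically by $K$, so $K=ml$ for some $l$. The irreducible representations of degree $t^{ml}$ are of the form $X_1(w_1)\cdots X_m(w_m)t^{ml}$. In the first case, the $X_i$ are representations of $H$ of parity $l$. In the second, they are representations of $U_n$ of homogeneous degree $l$. So $Z$ is trivial or generated by a power $z^k$, where
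$$z=t^{2m},\qquad\text{respectively}\qquad z=\det w_1\cdots\det w_m\,t^{mn}.$$
In the second case, $z^k$ is trivial on $S_N$ exactly when $mk$ is even.

Conversely, $z$ commutes with all $w_l$ and is inverted by $r$ and $s$. So the quotient of the crossed product by $z^k=1$ is a free module over $\Oo(H)^{\otimes m}$ or $\Oo(U_n^m)$, with a basis indexed by the corresponding dihedral group. In it, $r\ne1$ and $z$ has order $k$. Thus all the listed extensions occur. They are distinguished by the period, the relation between $a_m$ and $a_0$, and the group $Z$.
\end{proof}

\section{The quantum group generated by the subrepresentation}

In this section we prove Theorem~\ref{TC}. Let $S_N\subset H\subset O_n^+$, where $S_N$ acts on $V$. We first bound the length of a shortest relation, and then examine the short relations.

\subsection{Long relations}\label{secc.gap}

We treat two situations together.
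\begin{itemize}
\item[(a)] The quantum group is $H$, and $X=V$, $\delta=n$, $\mu=n-2$.
\item[(b)] The quantum group is some $S_N\subset K\subset S_N^+$, and $X=\C^N$ as an equivariant $\C$-$\C^N$-bimodule, $\delta=\sqrt N$, $\mu=\sqrt{N-2}$.
\end{itemize}
The equivariant bimodule maps between alternating products of $X$ and $\bar X$ form a subfactor planar algebra with loop value $\delta$ \cite{Ban05}. In (b), the endomorphisms of a product of length $j$ correspond to the fixed vectors of $(\C^N)^{\otimes j}$, and the Temperley--Lieb diagrams correspond to non-crossing partitions.

Let $X_j$ be the range of $f_j$, with either shading. Its dimension is $d_j=U_j(\delta)$, where $U_j$ are the Chebyshev polynomials, $U_{j+1}(x)=xU_j(x)-U_{j-1}(x)$. We write $\|\cdot\|_2$ for the norm given by the unnormalized planar trace. Let $m$ be the least length at which there is an endomorphism that is not Temperley--Lieb.

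\begin{prop}\label{P.gap}
If $4\le m<\infty$, then $X_{2\lfloor m/2\rfloor}$, with one of its two shadings, has a constituent of dimension at most $20^m\delta^2$. Consequently, $m\le4$ or $m=\infty$.
\end{prop}
\begin{proof}
Put $a=\lfloor m/2\rfloor$, and let $D$ be the least dimension of a constituent of $X_{2a}$ over both shadings. Put $t_j=U_j(\mu)/U_j(\delta)$ and $\eta=1-\mu/\delta$. The roots of $U_j$ lie in $[-2,2]$, so $1-t_j^2\le4j\eta$. The recursion shows that $U_{j+1}(x)/U_j(x)-x$ is non-decreasing and lies in $[-1,0]$ for $x\ge2$. Hence $t_{j+1}\le(1-\eta)t_j$ and $(\delta/2)^j\le U_j(\mu)\le d_j\le\delta^j$.

\step1{The trace of a transposition.}
Fix a transposition $g$. An object $A$ is a $\C^\Omega$-$\C^{\Omega'}$-bimodule, where each of $\Omega,\Omega'$ has $1$ or $N$ points. For $T\in\End A$, put
$$\ell(T)=(|\Omega^g|\,|\Omega'^g|)^{-1/2}\tr(Tg),$$
where $\tr$ is the operator trace and $\Omega^g$ the set of fixed points. This functional is tracial, and adding a strand multiplies it by $\mu$. So $\ell(f_j)=U_j(\mu)$.

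For $T\in\End(AB)$, let $\tilde T\colon\bar AA\to B\bar B$ be its rotation. There are vectors $g_A\in\bar AA$, each depending only on $A$, such that
$$\ell(T)=\langle\tilde Tg_A,g_{\bar B}\rangle .$$
Indeed, the duality map of $\bar AA$ is a positive multiple $\kappa_A$ of the natural pairing. So the matrix entries of $\tilde T$ are those of $T$ multiplied by $\kappa_A\kappa_{\bar B}$. We take for $g_A$ the matrix of $g$ on the part of $A$ lying over $\Omega^g$, multiplied by $\kappa_A^{-1}|\Omega^g|^{-1/2}$.

Let $A=X_j$ and $B=\bar A$. Taking $\tilde T=1$ gives $\|g_A\|^2=d_j$. Taking $T=1$ shows that the component of $g_A$ in the trivial subobject has squared norm $d_jt_j^2$.

Now let $T\in\End(X_aX_b)$, $b\le m$, have zero partial trace over its first strand. Then $\tilde T$ is supported on $X_{2a}\subset\bar X_aX_a$. Being an intertwiner, it has operator norm at most $D^{-1/2}\|T\|_2$. Neither its support nor its range contains the trivial object. Therefore
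\begin{equation}\label{eq.gap}
|\ell(T)|\le\frac{\|T\|_2}{\sqrt D}\sqrt{d_ad_b(1-t_a^2)(1-t_b^2)}\le\frac{4m\eta\,\delta^{(a+b)/2}}{\sqrt D}\|T\|_2 .
\end{equation}

\step2{A projection on $m+1$ strands.}
Let $\mathcal S$ be the space of endomorphisms on $m$ strands orthogonal to the Temperley--Lieb algebra. By minimality of $m$, its elements are killed by all caps. So a non-zero element, suitably rotated, embeds the irreducible object $X_{m-1}$ in $X_{m+1}$. Let $Q$ be the projection onto the image, and put $Q_0=Q-(d_{m-1}/d_{m+1})f_{m+1}$. Then $Q_0$ is orthogonal to the Temperley--Lieb algebra, $\|Q_0\|_2^2\le d_{m-1}$, and
$$\ell(Q_0)=d_{m-1}(t_{m-1}-t_{m+1})\ge\eta(\delta/2)^{m-1}.$$

For $S\in\mathcal S$, put $J(S)=(f_a\otimes1)(1\otimes S)(f_a\otimes1)$. Let $e$ be the cup-cap on the first two strands, so that $e(1\otimes S)e=0$. Wenzl's recursion for $f_a$ gives
$$\ell(J(S))=\mu\,\ell(S),\qquad\|J(S)\|_2^2=\Big(\delta-2\frac{d_{a-2}}{d_{a-1}}\Big)\|S\|_2^2\ge\frac\delta2\|S\|_2^2 .$$
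In $\End(X_aX_{m+1-a})$, write $Q_0=J(S)+Q_1$ with $Q_1\perp J(\mathcal S)$. The partial trace of $Q_1$ over the first strand is orthogonal to $\mathcal S$ and to the Temperley--Lieb algebra, so it vanishes. Applying \eqref{eq.gap} to $Q_1$ and to $S$, we get
$$\eta(\delta/2)^{m-1}\le|\ell(Q_1)|+\mu|\ell(S)|\le12m\eta\,\delta^mD^{-1/2}.$$
Hence $D\le36m^24^m\delta^2\le20^m\delta^2$.

If $m$ is odd, then $D=d_{m-1}$. If $m$ is even, then $D\ge d_{m-1}/\delta$ by reciprocity. For $m\ge5$, both give $D\ge2^{-m}\delta^{2+m/3}$. This is impossible for $\delta>40^3$.
\end{proof}

In situation (b), $m\le4$ means that the crossing is an intertwiner. So $K=S_N$ or $K=S_N^+$.

\subsection{Leading terms}

Suppose that Theorem~\ref{TC} fails for infinitely many $N$. Choose a counterexample $H$ for each such $N$, and take all limits along a free ultrafilter on these $N$. The number of tensor factors will stay bounded. The arguments of this and the next subsection apply to any such sequence of quantum groups containing $S_N$.

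For a partition $p$ with $|p|$ blocks, let $T_p$ be the usual tensor \cite{BS09}. The vectors $\hat T_p=N^{-|p|/2}T_p$ are asymptotically orthonormal. So a non-zero $S_N$-fixed vector $\xi\in V^{\otimes k}$ satisfies
$$\xi/\|\xi\|=\sum_pc_p\hat T_p+o(1),$$
where $p$ runs over partitions without singletons. The \emph{support} of $\xi$ is the set of $p$ with $c_p\ne0$. Operators are treated as vectors by rotation. A non-zero $S_N$-subrepresentation $Y\subset V^{\otimes k}$ has dimension of order $n^e$ for an integer $e$, its \emph{degree}.

\begin{lem}\label{L.local}
Let $j=2$ or $3$, and suppose that all $H$-constituents of $V_j$ have degree $j$. Let $p$ be in the support of an $H$-fixed vector. Then any $j$ cyclically consecutive points either lie in different blocks, or include two neighbours that form a block of size two.
\end{lem}
\begin{proof}
Let $\xi$ be a fixed unit vector, and apply $f_j$ to these legs. The reduced density matrix of $f_j\xi$ on them is an intertwiner of $V_j$ of trace at most one. So its norm is $O(n^{-j})$. Only $O(n^{j-1})$ multi-indices have a repeated entry. Hence $\langle f_j\xi,\hat T_p\rangle\to0$ if $p$ joins two of the points. The vector $(1-f_j)\xi$ is a sum of terms with a cup on two neighbouring legs.
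\end{proof}

A \emph{row} of a partition with $k$ upper and $k$ lower points is its restriction to one side, with the through-blocks marked. The \emph{rows of $Y$} are the rows of the partitions in the support of the projection $Q_Y$ onto $Y$.

\begin{lem}\label{L.rows}
Let $Y\subset V^{\otimes k}$ have degree $e$. Each row of $Y$ has exactly $e$ through-blocks, and the symmetric partition obtained by joining it to its mirror image is in the support of $Q_Y$. If $Y$ has only one row, then $d(Y)\le n^e(1+o(1))$.
\end{lem}
\begin{proof}
If $p$ has $t$ through-blocks, then $N^{t/2}\hat T_p$ is a partial isometry of rank $N^t$. So the inner product of $\hat T_p$ with $Q_Y/\sqrt{d(Y)}$ is $O(N^{-|t-e|/2})$. This proves the first claim. For two such partial isometries with $t=e$, counting blocks shows that their product has Hilbert--Schmidt norm $o(N^{e/2})$ unless the two rows being glued are equal. So in $Q_Y=Q_YQ_Y^*$, the coefficient of the symmetric partition with a given row is a positive multiple of $\sum|c_p|^2$, summed over the $p$ with that row. If there is only one row, then $Q_Y$ is approximated by an operator of rank at most $N^e$.
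\end{proof}

Suppose that Lemma~\ref{L.local} applies with $j=2$, and let $Y\subset V_k$ be an $H$-subrepresentation. Since $Q_Y$ is killed by the caps within a row, its rows obey the following rules.
\begin{enumerate}
\item[(R1)] A point that is alone in its block within the row belongs to a through-block.
\item[(R2)] Neighbours lie in different blocks. If Lemma~\ref{L.local} applies with $j=3$, so do points at distance two.
\item[(R3)] A through-block containing the first or last point contains no other point of the row.
\end{enumerate}
For (R3), note that an end point and its mirror image are cyclic neighbours.

\subsection{Short relations}

\begin{prop}\label{P.two}
If $m=2$, then $\sF$ or $\sB$ is an intertwiner of $H$.
\end{prop}
\begin{proof}
Otherwise $\End_H(VV)$ is spanned by $\sI$, $\sK$ and $T=\sF+d\sB$ with $d\ne0$. By \eqref{eq.eig}, $d=-2N/(N-2)$, and the constituents of $V_2$ are $V_+$ and $V\oplus V_-$. So Lemma~\ref{L.local} applies with $j=2$.

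Join three copies of the rotation invariant tensor $T$ in a triangle, with outer legs $12$, $34$, $56$. Each inner edge carries the projection $1-\frac1N\sum_{i,j}e_{ij}$ onto $V$. Write $[p]$ for the projection of $T_p$ to $V^{\otimes6}$. The terms with at most one factor $\sB$ have a rotation invariant sum. Modulo rotation invariant and Temperley--Lieb vectors, the triangle equals
$$-\frac{d^2}N\sum[125|346]+\frac{d^3}{N^2}\sum[12|3456],$$
where the sums run over the three even rotations. All these brackets have norm of order $N$. Subtract the rotation by one point and remove the Temperley--Lieb terms. We obtain an $H$-fixed vector whose support consists of the six distinct rotations of $125|346$. This contradicts Lemma~\ref{L.local}.
\end{proof}

\begin{prop}\label{P.three}
If $m=3$, then $H\subset O_n^*$ and $PH=PU_n$.
\end{prop}
\begin{proof}
Here $V_2$ is irreducible.

\step1{All constituents of $V_3$ have degree three.}
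Let $Y\subset V_3$ be a constituent of smaller degree. By the rules, its only row is $\mathsf{aba}$, with through-block $\mathsf b$. So $d(Y)\le n+o(n)$. We have $YV=V_2\oplus Z$ with $Z\subset V_4$ and $d(Z)=n(d(Y)-n)+1=o(n^2)$. A row of a subrepresentation of $V_4$ of degree one would be $\mathsf{abab}$ by (R1) and (R2), which (R3) forbids. So $d(Z)$ is bounded. Hence $d(Y)=n$, and $Z=\gamma$ is one-dimensional. It follows that $Y\cong\gamma V$, $\gamma\ne1$ and $\gamma V_2\cong V_2$.

The last equivalence is a unitary $U$ on $V_2$. It commutes with $S_N$, since $\gamma\subset V^{\otimes4}$ is trivial on $S_N$. The powers of $\gamma$ occur in $V_2V_2$, so $\gamma$ has a finite order $k>1$. Then $U^k$ is scalar and $\tr U^j=0$ for $0<j<k$. So $U$ has $k$ eigenspaces of equal dimension. These cannot be assembled from three spaces of dimensions $n$, $\binom n2$ and $\binom n2-1$.

\step2{Supports of even length consist of pairings that join odd points to even points.}
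Lemma~\ref{L.local} now applies with $j=3$. So points at distance two never lie in one block. An intertwiner $S$ on three strands that is killed by all caps has support $\{14|25|36\}$. After scaling, $\|S-\mathsf R\|_2=o(n^{3/2})$, where $\mathsf R$ reverses the three legs. The operator $\mathsf R(1-f_3)$ is Temperley--Lieb. By the bound on reduced density matrices, the intertwiner $S+\mathsf R(1-f_3)$ acts on any fixed unit vector as $\mathsf R$ does, up to $o(1)$. So the set of partitions occurring in supports is closed under exchanging points at distance two. Therefore no block contains two points of equal parity.

\step3{A second multiplication.}
Identify $V_2$ with the traceless matrices, and let $\tau$ be the normalized trace. Regard fixed vectors of $V_2^{\otimes k}$ as multilinear forms on self-adjoint matrices. Call a form \emph{real} if reversing its arguments conjugates it. The form $t_1=\tau(abc)$ is fixed. The vector $S$ gives a fixed form $t'$ asymptotic to $\tau(cba)$. By averaging, we may take $t'$ real and cyclic.

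For a real cyclic trilinear form $t$, put
$$q(t)(a,b,c,d)=\sum_x\big(t(a,b,x)t(x,c,d)-t(b,c,x)t(x,d,a)\big),$$
where $x$ runs over a self-adjoint orthonormal basis of $V_2$. This form is real and changes sign under rotation. We have $q(t_1)=-\omega$, where $\omega=\tau(ab)\tau(cd)-\tau(bc)\tau(da)$.

By Step~2, the fixed forms in four variables lie asymptotically in the span of the nine products of traces indexed by permutations without fixed points. The rotation orbits of these have sizes $1,1,1,2,4$. So the real fixed forms that change sign under rotation form a space of real dimension at most two.

Each fixed trilinear form is a multiple of an isometry $V_2\to V_2V_2$, and so is $\tau(cba)$. Hence we may compute $q$ with leading terms, up to $o(n^3)$. We get $q(t')=o(n^3)$. The coefficient of $\alpha$ in $q(t'+\alpha t_1)$ is asymptotic to
$$\tau(abdc)+\tau(acdb)-\tau(adbc)-\tau(acbd).$$
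This has norm of order $n^3$ and is asymptotically orthogonal to $\omega$. So there is a real $\alpha=o(1)$ such that $t_2=t'+\alpha t_1$ satisfies $q(t_2)=-\lambda\omega$ exactly. Contracting $a$ with $b$ shows that $\lambda=\|t_2\|^2/\|t_1\|^2$. We rescale so that $\lambda=1$.

The equation $q(t_2)=-\omega$ says that $a\cdot b=\tau(ab)1+\sum_xt_2(a,b,x)x$ defines an associative product. We have thus found a second $H$-equivariant C*-algebra structure on $1\oplus V_2$, with the same unit, involution and trace.

\step4{The second multiplication is the opposite one.}
By Lemma~\ref{L.SN}(2), there is an $S_N$-equivariant $*$-isomorphism $\psi$ from this algebra to $\End V$. It acts by a sign on each summand of $VV$. Since $t_2$ is asymptotic to $\tau(cba)$, the sign is $+1$ on $V_+$ and $-1$ on $V_-$. So $\psi=\sF+c\sK+d\sB$.

Let $m_1$ and $m_2$ be the two multiplication maps. The operator $m_1m_2^*=m_1(\psi\otimes\psi)m_1^*\psi$ is an $H$-intertwiner, so it is scalar on $V_2$. Hence $m_1(\psi\otimes\psi)m_1^*$ lies in the span of $\psi$ and $\sK$. After rotation, this says that $c\sI+\sF+d\sB$ satisfies a quadratic equation. By \eqref{eq.eig}, $d=0$. Then $c=0$, because $\psi$ is unital.

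So $\tau(cba)$ is $H$-fixed. Up to Temperley--Lieb terms it is the half-liberating pairing, so $H\subset O_n^*$. Thus $PH$ is a closed subgroup of $PU_n$ that is irreducible on $V_2$. It is infinite by Lemma~\ref{L.SN}(4), so its Lie algebra is that of $PU_n$.
\end{proof}

\begin{prop}\label{P.four}
The case $m=4$ does not occur.
\end{prop}
\begin{proof}
Here $V_2$ and $V_3$ are irreducible. By the rules, a subrepresentation of $V_4$ of degree at most two has the single row $\mathsf{abca}$, with through-blocks $\mathsf b,\mathsf c$. A subrepresentation of $V_5$ of degree at most two has the single row $\mathsf{abcab}$, with through-block $\mathsf c$. So the constituents of degree at most two have total dimension at most $n^2(1+o(1))$ in $V_4$, and at most $n(1+o(1))$ in $V_5$. Also, $V_4$ has no one-dimensional constituent.

By Proposition~\ref{P.gap}, $V_4$ has a constituent $Y$ of degree two. Since $YV\supset V_3$, Lemma~\ref{L.SN}(3) gives $d(Y)\ge n^2-1$. So $Y$ is unique. Write $YV=V_3\oplus Z$ with $Z\subset V_5$. Then $d(Z)=n(d(Y)-n^2+2)$ is a positive multiple of $n$ and is $o(n^3)$. Hence $d(Z)=n$ and $d(Y)=n^2-1$.

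Each constituent $Z'$ of $Z$ satisfies $Z'V\supset Y$. So $Z$ is irreducible, and $ZV=Y\oplus\gamma$ with $\gamma$ one-dimensional. Therefore
$$Z\cong\gamma V,\qquad Y\cong\gamma V_2,\qquad\gamma V_3\cong V_3 .$$
We have $\gamma\ne1$, because $\Mor(V_2,V_4)=0$. The representation $\gamma^{-1}V_2$ lies in $V_3V=V_2\oplus V_4$, so it is $V_2$ or $\gamma V_2$. As $V_2V_2$ has no non-trivial one-dimensional constituent, this forces $\gamma^2=1$. The dimension bound in $V_5$ gives $\bar Z\cong Z$, that is, $V\gamma\cong\gamma V$. Since $\gamma\subset V^{\otimes6}$ is trivial on $S_N$, this equivalence is scalar. So $\gamma$ is central.

Let $S_N\subset H_0\subset H$ be defined by $\gamma=1$. Its intertwiner spaces are $\Mor_H(A,B)\oplus\Mor_H(\gamma A,B)$. So $V_2$ is irreducible for $H_0$, and $\End_{H_0}(V_3)$ is spanned by $1$ and a unitary of trace zero. Thus $V_3$ splits into two constituents of equal dimension. But $PH_0=PU_n$ by Proposition~\ref{P.three}, so the two dimensions are $n^2(n\pm1)/2-n$. This is a contradiction.
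\end{proof}

\begin{proof}[Proof of Theorem~\ref{TC}]
By Propositions \ref{P.gap} and \ref{P.four}, $m\in\{2,3,\infty\}$. We claim that $H$ is contained in one of $S_N'$, $S_N'^+$, $O_n$, $O_n^*$, $O_n^+$ and has the same projective version. For $m=\infty$ this is clear, and for $m=3$ it is Proposition~\ref{P.three}.

Let $m=2$ and apply Proposition~\ref{P.two}. If $\sB$ is an intertwiner, then $H\subset S_N'^+$ by \cite[Proposition 6.3]{GW20}, which says that $\sB$ generates the category of $S_N'^+$ on $V$. So $S_N\subset PH\subset S_N^+$, and $PH$ is $S_N$ or $S_N^+$ by Proposition~\ref{P.gap}. If $\sF$ is an intertwiner, then $H$ is a group. If it is finite, then $PH=S_N$ by Lemma~\ref{L.SN}(4). Otherwise its Lie algebra is that of $O_n$, because $V_-$ is irreducible. This proves the claim.

Let $H'$ be the quantum group found in the claim. Its irreducible representations stay irreducible on $H$. If $H\ne H'$, then an odd one-dimensional representation of $H'$ is trivial on $H$, and so on $S_N$. There is no such representation if $H'\supset O_n$. For $H'=S_N'$ or $S_N'^+$, the only one is the generator $s$ of $\hat\Z_2$, and we get $H=S_N$ or $S_N^+$. So $H$ is on the list, contrary to its choice.
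\end{proof}

\end{document}
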